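# On the tetrahedral $\mathbb Z_2$ eigensection and the Harvey–Lawson cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we find the special Lagrangian geometry behind the simplest vertex singularity of $\mathbb Z_2$ harmonic 1-forms in dimension three, the tetrahedral cone of Taubes and Wu. This cone has degree less than two, so the linear theory fails near its vertex.

We construct a special Lagrangian in $\mathbb C^3$ which is a two-valued graph over all of $\mathbb R^3$, is asymptotic to the Taubes–Wu 1-form at infinity, and has a Harvey–Lawson cone as its only singularity. We then deform it to three families of complete, smooth, embedded special Lagrangians with the same asymptotics. The main tool is a concavity principle for the special Lagrangian equation of subcritical phase.

## 1. Introduction

Let $\mathfrak p\subset S^2$ consist of $2n$ points, and let $\mathcal I_{\mathfrak p}$ be the flat real line bundle on $S^2\setminus\mathfrak p$ with monodromy $-1$ around each of them. An eigensection $f$ of the Laplacian on $\mathcal I_{\mathfrak p}$ is called **critical** if $|f|$ and $|\mathrm df|$ tend to zero at $\mathfrak p$. If its eigenvalue is $\mu(\mu+1)$, then $\mathrm d(r^\mu f)$ is a homogeneous $\mathbb Z_2$ harmonic 1-form on $\mathbb R^3$. Such forms are the tangent cones in Taubes' regularity theory [Ta]. Taubes and Wu [TW] found the first examples with more than two branch rays. Chen and He [CH1] found infinitely many for each $n>1$ and proved that the tetrahedral ones are rigid; see also [HHS].

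One reason to study these forms is that they linearize branched special Lagrangians. Write $\mathbb C^3=\mathbb R^3_x\oplus i\mathbb R^3_y$ and $\Omega=\mathrm dz_1\wedge\mathrm dz_2\wedge\mathrm dz_3$. The graph of $Du$ is calibrated by $\operatorname{Re}\Omega$ when
$$F(D^2u):=\sum_{j=1}^3\arctan a_j=0,\tag{1.1}$$
where the $a_j$ are the eigenvalues of $D^2u$. This equation implies $\Delta u=\det D^2u$. He [He] proved that a non-degenerate $\mathbb Z_2$ harmonic 1-form with smooth branch set on a compact special Lagrangian generates a family of branched special Lagrangians. That theorem does not allow vertices, and the simplest vertex already presents a new difficulty.

Let
$$K=\{x_1+x_2>0,\ x_2+x_3>0,\ x_1+x_3>0\}$$
be the cone over one face of a regular tetrahedron. Let $Z$ be the union of the four rays through the vertices $(-1,1,1)$, $(1,-1,1)$, $(1,1,-1)$ and $(-1,-1,-1)$. Let $f>0$ be the first Dirichlet eigenfunction of $K\cap S^2$, with eigenvalue $\lambda=\mu(\mu+1)$, and put $h=r^\mu f$. Odd reflection extends $f$ to the first Taubes–Wu tetrahedral eigensection, and $\pm\mathrm dh$ is a $\mathbb Z_2$ harmonic 1-form branched along $Z$.

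Numerically $\lambda\approx5.159$ and $\mu\approx1.83$ [DS]. Since $\mu<2$, the cubic term in $\Delta u=\det D^2u$ dominates near the vertex, however small a multiple of $h$ we take. This raises the following question.

**Question 1.1.** *Is there a special Lagrangian in $\mathbb C^3$ asymptotic to $\pm\mathrm dh$? If so, what takes the place of the vertex?*

There is a natural candidate for the second part. The Harvey–Lawson cone [HL1]
$$\mathcal C=\{|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in(-\infty,0]\}$$
projects two-to-one onto $\mathbb R^3$, with branch set $Z$. This fact is familiar in symplectic topology [TZ, ELPS], and a close relation between $\mathcal C$ and the tetrahedral eigensections is suggested in [CH1]. However, the potential of $\mathcal C$ has degree $2$ rather than $\mu$. We prove that the two cones are the two ends of a single special Lagrangian.

**Theorem 1.2.** *There is a closed set $L\subset\mathbb C^3$, supporting an integral cycle calibrated by $\operatorname{Re}\Omega$, with the following properties.*

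1. *$L\setminus\{0\}$ is a smooth embedded submanifold. It is the graph of a two-valued 1-form $\pm\mathrm du$ on $\mathbb R^3\setminus\{0\}$, branched exactly along $Z$.*
2. *As $\rho\to0$, $\rho^{-1}L$ converges to $\mathcal C$ with multiplicity one, smoothly away from the origin.*
3. *As $R\to\infty$, $\pm R^{-\mu}u(R\,\cdot)$ converges to $\pm h$, smoothly away from $Z$. In particular, the tangent cone of $L$ at infinity is $\mathbb R^3$ with multiplicity two.*

The singular point can be removed without changing the asymptotics.

**Theorem 1.3.** *For $j=1,2,3$ and all small $\varepsilon>0$, there is a complete, smooth, properly embedded special Lagrangian $L_j^\varepsilon\cong S^1\times\mathbb R^2$ in $\mathbb C^3$ whose distance to $L$ tends to zero at infinity. It is asymptotic to $\pm\mathrm dh$ in the sense of Theorem 1.2(3). As $\varepsilon\to0$, it converges to $L$, smoothly away from the origin.*

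Thus, as $\delta\to0$, the smooth special Lagrangians $\delta L_j^\varepsilon$ converge to the double plane, and their two sheets are $\pm\delta^{2-\mu}\mathrm dh$ to leading order. To our knowledge, these are the first complete special Lagrangians asymptotic to a $\mathbb Z_2$ harmonic 1-form whose branch set has a vertex.

The closest earlier work is that of Franceschini, Mazzeo and Minter [FMM], who use the Taubes–Wu symmetry to construct two-valued minimal graphs with stratified branch sets. Their height function is modelled on $h$, whose degree exceeds one, so the vertex is a flat branch point. Our height function is $\mathrm dh$, whose degree is less than one. Chen and He [CH2] resolve vertices within the linear theory by changing the metric. Here the metric stays flat.

We obtain $L$ by solving (1.1) on $K$ with zero boundary values and reflecting. Its dilates resemble the Hardt–Simon foliation on one side of a minimal cone [HS]. The difficulty is regularity. Phase zero is subcritical, and viscosity solutions of subcritical phase can be singular [NV, WY] and can have non-minimal gradient graphs [MSa]. For regularity under semiconvexity assumptions, see [MSh].

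We show that $\sqrt u$ is concave, which gives interior smoothness. The proof uses the envelope method of Alvarez, Lasry and Lions [ALL], which Salani [Sa] applied to Hessian equations. The new ingredient is Lemma 3.1, a change of variables in the spirit of Yuan's rotation [Yu], under which the equation acquires the convexity that the method requires. Concavity also gives a sharp mass bound, from which we deduce regularity along the faces and edges of $K$. Theorem 1.3 then follows by gluing in the manner of Joyce [Jo].

## 2. The two homogeneous models

In this section, we describe $h$ and $\mathcal C$ as functions on $K$ and compare them.

We write $r=|x|$, $t=\operatorname{dist}(x,\partial K)$ and $d=\operatorname{dist}(x,Z)$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to uniform constants.

Let $W\cong S_4$ be the symmetry group of the tetrahedron, generated by permutations of the coordinates and changes of two signs. It acts on $\mathbb C^3$ by $g(x+iy)=gx+igy$. The stabilizer of $K$ is $S_3$, and the four images of $K$ tile $\mathbb R^3$. We call their open faces **walls**.

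For a symmetric matrix $A$, the number
$$\det(I+iA)=1-\sigma_2(A)+i(\operatorname{tr}A-\det A)\tag{2.1}$$
has argument $F(A)$. Hence $F(A)\ge0$ whenever $F(A)>-\pi$ and $\operatorname{tr}A\ge\det A$.

### 2.1. The tetrahedral eigensection

**Lemma 2.1.** *On $K$ we have*
$$h\asymp r^{\mu-3/2}d^{1/2}t,\qquad |Dh|\asymp r^{\mu-3/2}d^{1/2},\qquad h\,|\det D^2h|\lesssim r^{2\mu-4}|Dh|^2 .$$

*Proof.* By homogeneity we may take $r=1$. Away from the corners of $K\cap S^2$, the function $f$ is smooth up to the boundary and the Hopf lemma applies.

Each corner has angle $2\pi/3$. In polar coordinates $(s,\varphi)$ at a corner, separation of variables gives
$$f=c\,s^{3/2}\sin(3\varphi/2)+O(s^3),\qquad c>0,\tag{2.2}$$
and this expansion can be differentiated. The first two estimates follow, together with $|D^2h|\lesssim d^{-1/2}$.

Finally, $D^2h\,x=(\mu-1)Dh$ and $x\cdot Dh=\mu h$. So the radial-radial entry of $D^2h$ is $O(d^{3/2})$ and the mixed radial entries are $O(d^{1/2})$. Hence $\det D^2h=O(d^{1/2})$, which gives the third estimate. $\square$

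### 2.2. The Harvey–Lawson cone as a two-valued graph

Parametrize $\mathcal C\setminus\{0\}$ by $z_j=\rho e^{i\theta_j}$, with $\theta_1+\theta_2+\theta_3\equiv\pi$ modulo $2\pi$. Put $c_j=\cos\theta_j$ and $s_j=\sin\theta_j$. The lines $s_j=0$ cut the torus into eight triangles, which are permuted transitively by $W$ and complex conjugation.

**Lemma 2.2.** *The part of $\mathcal C$ where $\theta_j>0$ and $\sum\theta_j=\pi$ is the graph of $DU$ over $K$, where $U=\rho^2s_1s_2s_3$. Moreover, $D^2U$ has signature $(+,-,-)$, and*
$$F(D^2U)=0,\qquad \Delta U=\det D^2U=\frac{s_1s_2s_3}{1+c_1c_2c_3},\qquad U\asymp r^{2-\mu}h .$$

*Proof.* With respect to $(\rho,\theta_1,\theta_2)$, the Jacobian of $x$ is $\rho^2(1+c_1c_2c_3)$ and that of $y$ is $\rho^2s_1s_2s_3$. We also have
$$x_1+x_2=2\rho\sin(\theta_3/2)\sin(\theta_2+\theta_3/2),\tag{2.3}$$
and similarly after permuting the indices. So $x$ is a proper local diffeomorphism to $K$, hence a diffeomorphism.

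On a Lagrangian cone, $y\cdot\mathrm dx$ is the differential of $\frac12x\cdot y$, which equals $U$. At $\theta_j=\pi/3$, the eigenvalues of $D^2U$ are $\sqrt3,-1/\sqrt3,-1/\sqrt3$, so $F=0$ there. The phase is constant and $\det D^2U>0$, which gives the equation and the signature everywhere.

For the last claim take $\rho=1$. It is clear away from the corners. Near the corner where $\theta_2\ge\theta_3$ are small, (2.3) gives $t\asymp\theta_2\theta_3$ and $d\asymp\theta_2^2$. Thus $U\asymp\theta_2^2\theta_3\asymp d^{1/2}t$, and Lemma 2.1 applies. $\square$

**Lemma 2.3.** *We have $5/3<\mu<2$.*

*Proof.* Integration over $K\cap S^2$ gives $0<\int f\Delta U=(6-\lambda)\int fU$, so $\mu<2$.

By the Faber–Krahn inequality, $\lambda$ is at least the first eigenvalue of the cap of radius $\pi/3$. On this cap, the positive function $g=\cos(3s/2)$ satisfies
$$-\Delta g/g=\tfrac94+\tfrac32\cot s\,\tan(3s/2)\ge\tfrac92 .$$
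Hence $\lambda\ge9/2>40/9$, and so $\mu>5/3$. $\square$

The following barrier will identify the tangent cone at the origin.

**Lemma 2.4.** *Let $0<m<1$. If $\kappa>0$ is small enough, then $w=m(1+r^2)^{-\kappa}U$ satisfies $F(D^2w)>0$ in $K$.*

*Proof.* Let $\chi$ be a function of $r$. The graph of $D(\chi U)$ is parametrized by
$$(\rho,\theta)\mapsto x+i(\chi y+UD\chi),$$
and this map is smooth on the whole torus. Pulling back $\operatorname{Im}\Omega$, we see that
$$P=(1+c_1c_2c_3)\,(\operatorname{tr}-\det)\big(D^2(\chi U)\big)$$
is a polynomial in $(b_0,b_1,b_2)=(\chi,r\chi',r^2\chi'')$ whose coefficients are smooth functions on the torus.

Near a wall, $\chi U$ is odd under reflection in that wall. So its Hessian has zero trace and zero determinant on the wall. The coefficients of $P$ therefore vanish on all the lines $s_j=0$, and are smooth multiples of $s_1s_2s_3$. By Lemma 2.2, for bounded $b$,
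$$P=s_1s_2s_3\big(b_0-b_0^3+O(|b_1|+|b_2|)\big).$$

For $\chi=m(1+r^2)^{-\kappa}$ we have $b_0\le m$ and $|b_1|+|b_2|\lesssim\kappa b_0$. Hence $\sin F(D^2w)>0$ for all small $\kappa\ge0$. At $\kappa=0$ the signature gives $-\pi<F<\pi/2$, so $F>0$. This persists by continuity in $\kappa$. $\square$

## 3. Concavity and the Dirichlet problem on $K$

In this section, we solve (1.1) on $K$. Sub- and supersolutions are meant in the viscosity sense, and $J^{2,+}$ denotes the set of upper second order jets. We use Perron's method, the comparison principle for (1.1) on bounded domains [HL2], and the theorem on sums [CIL, Theorem 3.2].

We also use two facts from [ALL].

- **(A)** A continuous function is convex if $X\ge0$ for all of its upper jets $(p,X)$.
- **(B)** If $g$ is concave and $(p,X)\in J^{2,+}g(x)$, then there are $(p_k,X_k)\in J^{2,+}g(x_k)$ with $(x_k,p_k)\to(x,p)$, $X_k\le0$ and $X_k\le X+o(1)$.

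Fact (B) follows by applying Jensen's lemma to the sup-convolutions of $g$, which are again concave [CIL, Appendix].

### 3.1. Concave envelopes

The set $\{F\ge0\}$ is not convex. The following lemma is the substitute that we need.

**Lemma 3.1.** *Let $p\in\mathbb R^3$ and $0\le\eta<\frac\pi2-\arctan|p|^2$. Then the set of positive definite matrices $B$ with $F(p\otimes p-B^{-1})\ge-\eta$ is convex.*

*Proof.* Put $a=|p|^2$ and $N=I+i\,p\otimes p$. Then $iN^{-1}=P+iG$, where
$$P=\frac{p\otimes p}{1+a^2},\qquad G=I-\frac{a\,p\otimes p}{1+a^2}>0 .$$
Since $N-iB^{-1}=N(B-iN^{-1})B^{-1}$, we get
$$\det\big(I+i(p\otimes p-B^{-1})\big)=(1+ia)\,\frac{\det G}{\det B}\prod_j(k_j-i),$$
where the $k_j$ are the eigenvalues of $\tilde B=G^{-1/2}(B-P)G^{-1/2}$. Taking arguments, with $\operatorname{arccot}$ valued in $(0,\pi)$,
$$F(p\otimes p-B^{-1})=\arctan a-\sum_j\operatorname{arccot}k_j .$$
There is no multiple of $2\pi$ here, because both sides are continuous in $B$ and agree as $B\to\infty$.

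Our set is therefore given by $\sum\operatorname{arccot}k_j\le\arctan a+\eta$. The right side is less than $\pi/2$, which forces $\tilde B>0$. The function $\operatorname{arccot}$ is convex on $(0,\infty)$, so $\operatorname{tr}\operatorname{arccot}\tilde B$ is convex on positive definite matrices. Since $\tilde B$ is affine in $B$, the lemma follows. $\square$

The same conclusion holds with the trace in place of $F$, because $\operatorname{tr}B^{-1}$ is convex.

**Proposition 3.2.** *Let $w$ be upper semicontinuous on $\overline K$, with $\max(0,\frac12h-C)\le w\le h$, and let $\hat v$ be the concave envelope of $v=\sqrt w$. Then $\hat v$ is continuous and vanishes on $\partial K$. If $w$ is a subsolution of (1.1), then so is $\hat v^2$. The same holds for the Laplace equation.*

*Proof.* Let $l_1,l_2,l_3$ be the linear forms defining $K$. By Lemma 2.1, $\sqrt h$ is bounded by a multiple of the concave function
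$$(l_1l_2l_3)^{1/4}(l_1+l_2+l_3)^{\mu/2-3/4}.$$
This proves the first assertion.

Let $x\in K$ and $(p,X)\in J^{2,+}\hat v(x)$. We must show that $F(2p\otimes p+2\hat v(x)X)\ge0$. By (B), we may assume $X\le0$.

The affine function $\Lambda=\hat v(x)+p\cdot(\,\cdot-x)$ lies above $v$. For $e\in\overline K\setminus\{0\}$, Lemma 2.1 shows that $v(x+se)\to\infty$ as $s\to\infty$. Hence $p\cdot e>0$. Since $v$ grows sublinearly, $\Lambda-v$ grows linearly at infinity. Consequently $x$ is a finite convex combination of points where $v=\Lambda$.

As $\Lambda(0)\ge0$, we have $\Lambda>0$ on $\overline K\setminus\{0\}$. So these points lie in $K$, except possibly for the origin, where $v=0$. Discarding the origin, we obtain $x_i\in K$ and $\tau_i>0$ with $\sum\tau_i\le1$ and
$$x=\sum\tau_ix_i,\qquad \hat v(x)=\sum\tau_iv_i,\qquad v_i:=v(x_i)>0 .$$
Moreover, $\sum\tau_iv(x_i')\le\hat v(\sum\tau_ix_i')$ for all $x_i'\in K$.

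For $\epsilon>0$, the theorem on sums gives $(p,X_i)\in\overline J^{2,+}v(x_i)$ such that, for all vectors $\xi_i$ and $\xi=\sum\tau_i\xi_i$,
$$\sum\tau_i\langle X_i\xi_i,\xi_i\rangle\le\langle X\xi,\xi\rangle+\epsilon\sum\tau_i|\xi_i|^2 .$$
Since $X\le0$, we have $X_i\le\epsilon I$. So $Y_i=2\epsilon I-X_i$ is positive definite, and $\sum\tau_i\langle Y_i\xi_i,\xi_i\rangle\ge-\langle X\xi,\xi\rangle$. Minimizing over the $\xi_i$ with $\xi$ fixed gives
$$X\ge-Y,\qquad Y:=\Big(\sum\tau_iY_i^{-1}\Big)^{-1}.$$

As $w$ is a subsolution and $F$ is Lipschitz, $F(2p\otimes p-2v_iY_i)\ge-C\epsilon$. On the other hand,
$$(2\hat v(x)Y)^{-1}=\sum\frac{\tau_iv_i}{\hat v(x)}\,(2v_iY_i)^{-1}$$
is a convex combination. For small $\epsilon$, Lemma 3.1 now gives
$$F(2p\otimes p+2\hat v(x)X)\ge F(2p\otimes p-2\hat v(x)Y)\ge-C\epsilon .$$
Let $\epsilon\to0$. The proof for the Laplacian is the same. $\square$

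**Corollary 3.3.** *The function $\sqrt h$ is concave, and $F(D^2h)\le0$.*

*Proof.* Apply Proposition 3.2 to the harmonic function $h$. Then $\hat v^2=r^\mu\hat f$, where $\hat f$ is continuous, vanishes on the boundary, and satisfies $-\Delta\hat f\le\lambda\hat f$ weakly. Test with $(\hat f-\epsilon)_+$ and let $\epsilon\to0$. This shows that $\hat f\in H_0^1$ has Rayleigh quotient at most $\lambda$. Hence $\hat f$ is a multiple of $f$, and $\sqrt h$ is concave.

It follows that $D^2h\le Dh\otimes Dh/2h$. So the eigenvalues of $D^2h$ are $b+c,-b,-c$ with $b,c\ge0$. The second claim follows from $\arctan(b+c)\le\arctan b+\arctan c$. $\square$

### 3.2. Existence and interior regularity

Put $\gamma=(4-2\mu)/\mu\in(0,1)$.

**Lemma 3.4.** *There is a positive subsolution $\underline u$ on $K$ with $h-Ch^{1-\gamma}\le\underline u\le h$.*

*Proof.* Define $\phi$ by $\phi(0)=0$ and $\phi'(s)=(1+Ms^{-\gamma})^{-1/2}$, and put $\underline u=\phi(h)$. The bounds are clear, and
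$$s\phi''=\tfrac\gamma2Ms^{-\gamma}\phi'^3\le\tfrac12\phi' .$$

Let $H=D^2h$ and $A=D^2\underline u=\phi'H+\phi''Dh\otimes Dh$. Using $Hx=(\mu-1)Dh$, we compute
$$\operatorname{tr}A-\det A=\phi''|Dh|^2-\phi'^2\Big(\phi'+\frac{\mu}{\mu-1}h\phi''\Big)\det H .$$
The term in parentheses is at most $3\phi'$. By Lemma 2.1 and $h\lesssim r^\mu$, we have $|\det H|\le Eh^{-1-\gamma}|Dh|^2$ for some constant $E$. Therefore
$$\operatorname{tr}A-\det A\ge\big(\tfrac12\gamma M-3E\big)\,h^{-1-\gamma}\phi'^3|Dh|^2,$$
which is nonnegative for large $M$. Finally, $F(A)\ge F(\phi'H)>-\pi$, so $F(A)\ge0$. $\square$

**Proposition 3.5.** *There is a positive $S_3$-invariant solution $u\in C(\overline K)\cap C^\infty(K)$ of (1.1) such that $\sqrt u$ is concave and*
$$h-Ch^{1-\gamma}\le u\le h.\tag{3.1}$$
*It is the only nonnegative continuous viscosity solution which vanishes on $\partial K$ and satisfies $|u-h|\le\delta h+C_\delta$ for every $\delta>0$.*

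*Proof.* Let $u$ be the supremum of all subsolutions $w$ with $0\le w\le h$. It is itself such a subsolution, it is $S_3$-invariant, and $u\ge\underline u$. By Proposition 3.2 and Corollary 3.3, the square of the concave envelope of $\sqrt u$ belongs to the same class. Hence $v=\sqrt u$ is concave. Since $h$ is a supersolution, Perron's argument shows that $u$ is a solution.

Next we prove smoothness. The concavity of $v$ makes $u$ locally semiconcave. For the opposite bound, let $(p,X)$ be an upper jet of $v$ with $X\le0$, and put $A=2p\otimes p+2vX$. Its eigenvalues satisfy $a_1\le2|p|^2$ and $a_3\le a_2\le0$. Since $F(A)\ge0$, we get $a_3\ge-2|p|^2$. By (B), this lower bound holds for all upper jets. By (A), $u$ is locally semiconvex.

Thus $u\in C^{1,1}_{\rm loc}$, and the graph of $Du$ is a calibrated Lipschitz graph. Lipschitz weak solutions of the minimal surface system in three variables are real analytic [FC]. So $u$ is smooth in $K$.

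For uniqueness, let $w$ be another such solution and put $e_0=(1,1,1)/\sqrt3$. For $\rho<1$ and $\epsilon>0$, consider the solution $u'(x)=\rho^{-2}u(\rho(x+\epsilon e_0))$. We have $h(x+\epsilon e_0)\ge h(x)$, and by Lemma 2.1 the left side tends to infinity as $|x|\to\infty$ in $\overline K$. Since $\rho^{\mu-2}>1$, it follows that $w\le u'$ for large $|x|$. This also holds on $\partial K$, hence everywhere by comparison. Letting $\epsilon\to0$ and $\rho\to1$ gives $w\le u$. The reverse inequality is proved in the same way. $\square$

We record two consequences of concavity. First, if $e$ is a unit vector and $x\pm be\in\overline K$, then
$$|\partial_eu(x)|\le2u(x)/b.\tag{3.2}$$
Taking $b=t$ gives
$$|Du|\lesssim r^{\mu-3/2}d^{1/2}.\tag{3.3}$$
Second, $\partial_eu\ge0$ for all $e\in\overline K$, and $\partial_{e_0}u>0$. As $e_0$ is an interior point of $K$, this gives $\partial_{e_0}u\gtrsim|Du|>0$.

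## 4. Reflection and regularity

In this section, we reflect the graph $\Gamma$ of $Du$ and prove that the result is smooth away from the origin. We use the monotonicity formula and the compactness theorem for calibrated integral currents. We also use Allard's theorem [Al]: a stationary integral varifold is a smooth graph, with estimates, wherever its mass ratio is close to one. In particular, convergence to a smooth limit of multiplicity one is smooth.

### 4.1. The mass bound

**Lemma 4.1.** *For every nonnegative $\eta\in C_c^\infty(\mathbb R^3)$,*
$$\int_\Gamma\eta(x)\le\int_K\eta+C\int_K|Du|^2|D^2\eta| .$$

*Proof.* By (2.1), the volume element of $\Gamma$ is $1-\sigma_2(D^2u)\ge1$. Put $T=(\Delta u)I-D^2u$ and $S=Du\otimes Du-|Du|^2I$. Then
$$2\sigma_2(D^2u)=\operatorname{div}(T\,Du),\qquad T\,Du=\operatorname{div}S .$$

The set $\{u>\epsilon\}$ is convex, and its boundary is smooth with inner normal $\nu=Du/|Du|$. On this boundary we have $S\nu=0$ and
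$$\langle T\,Du,\nu\rangle=|Du|\operatorname{tr}(D^2u|_{\nu^\perp})\le0 .$$
Two integrations by parts therefore give
$$-2\int_{\{u>\epsilon\}}\eta\,\sigma_2(D^2u)\le\int_{\{u>\epsilon\}}\langle T\,Du,D\eta\rangle=-\int_{\{u>\epsilon\}}\langle S,D^2\eta\rangle .$$
Let $\epsilon\to0$. $\square$

The images of $\Gamma$ under $W$ and complex conjugation are eight disjoint graphs, two over each of the four cones. Orient them by projection to $\mathbb R^3_x$. They are all calibrated by $\operatorname{Re}\Omega$. We write $L$ both for their sum and for its support.

**Proposition 4.2.** *The current $L$ is a calibrated integral cycle. Its density is $2$ at infinity and less than $2$ at every point.*

*Proof.* By Lemma 4.1 and (3.3), $L$ has locally finite mass.

Consider a face of $K$, with unit normal $n$ and reflection $\mathsf R$. The involution $\iota(x,y)=(\mathsf Rx,-\mathsf Ry)$ has fixed set
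$$\Pi=\{x\cdot n=0,\ y\in\mathbb Rn\}.$$
Near an interior point of the face, (3.2) gives
$$|y\cdot e|\le C|x\cdot n|\quad\text{on }L,\ \text{for unit vectors } e\perp n.\tag{4.1}$$
So $\partial\Gamma$ is, locally, a flat chain supported in $\Pi$. The push-forward of a flat chain depends only on the restriction of the map to its support [Fe, 4.1.15]. Hence $\iota_\#\partial\Gamma=\partial\Gamma$ there. As $-\iota_\#\Gamma$ is one of our eight graphs, symmetry shows that $\partial L$ vanishes over every wall.

By (3.3), $\partial L$ is then supported in $Z\times\{0\}$. A flat 2-chain supported in an $\mathcal H^2$-null set is zero [Fe, 4.1.20]. So $\partial L=0$.

Apply Lemma 4.1 to $\eta(x/R)$, where $\eta$ approximates the indicator function of the unit ball. By (3.3), the error term is $O(R^{2\mu-1})=o(R^3)$. So the density at infinity is at most $2$. It equals $2$, because $L$ covers $\mathbb R^3$ twice and $|y|=o(|x|)$ on $L$.

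If the density at a point were $2$, monotonicity would make $L$ a cone about that point. Since $|y|=o(|x|)$, this would force $y$ to be constant on $L$, which is false. $\square$

### 4.2. Regularity along the walls and rays

**Lemma 4.3.** *Every tangent cone $T$ of $L$ has multiplicity one and a smooth connected link. If $T$ lies in a real hyperplane, then it is a plane.*

*Proof.* The density of $T$ is everywhere less than $2$. At a nonzero point, its tangent cones are products of a line with a two-dimensional area-minimizing cone. Such a cone is a sum of planes, so here it is a single plane. By Allard's theorem, the link is smooth and has multiplicity one. Each component of the link contributes at least $1$ to the density, so there is only one component.

If $T\subset\nu^\perp$, then $i\nu$ is everywhere tangent to the Lagrangian $T\setminus\{0\}$. So $T$ is invariant under translation by $i\nu$. It is therefore smooth at its vertex, and hence a plane. $\square$

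**Proposition 4.4.** *The set $L\setminus\{0\}$ is a smooth embedded submanifold. Its projection to $\mathbb R^3\setminus\{0\}$ is a double cover branched along $Z$. Moreover, $u\gtrsim U$ on $K\cap S^2$.*

*Proof.* Let $T$ be a tangent cone of $L$ at a point $q\ne0$.

*Walls.* Suppose $q$ lies over a wall. Then (4.1) holds on $T$. If $x\cdot n$ vanishes on $T$, then $T$ lies in a hyperplane. Otherwise, let $\mathcal D$ be a nodal domain of $x\cdot n$ in the link.

Linear functions are eigenfunctions on the link with eigenvalue $2$. Thus $x\cdot n$ is a first Dirichlet eigenfunction of $\mathcal D$. For $e\perp n$, the function $y\cdot e$ vanishes on $\partial\mathcal D$ by (4.1), so it is a multiple of $x\cdot n$ on $\mathcal D$. By analyticity this relation holds on all of $T$, and again $T$ lies in a hyperplane. By Lemma 4.3 and Allard's theorem, $L$ is smooth at $q$.

The plane $T$ is a graph over $\mathbb R^3_x$. Otherwise (4.1) gives $in\in T$. Then $x\cdot n=0$ on $T$, since $T$ is Lagrangian, and so $T=\Pi$ by (4.1). This is impossible, because $\operatorname{Re}\Omega$ vanishes on $\Pi$.

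Hence the odd reflection of $u$ across each open face of $K$ is a smooth solution. The Hopf lemma gives $Du\neq0$ on these faces. So $L$ is a two-sheeted cover of $\mathbb R^3\setminus Z$. Three walls meet along each ray, so the monodromy around it is $-1$.

*Rays.* Suppose $q$ lies over a ray with unit direction $e$. Then $y(q)=0$ by (3.3), and (3.2) gives $|y\cdot e|\lesssim d^{3/2}$ near $q$. Hence $T\subset\{y\cdot e=0\}$, and $L$ is smooth at $q$.

The plane $T$ contains $e$. It is invariant under complex conjugation and under the rotation of order three about $e$. So it is either $\mathbb R^3_x$ or $\mathbb Re\oplus ie^\perp$. The first case is impossible, because both sheets accumulate at $q$.

This holds at every point of the ray. Thus $x\cdot e$ and the component $y^\perp$ of $y$ normal to $e$ are coordinates on $L$, and $x^\perp$ vanishes to second order along the ray. That is, $d\lesssim|y|^2$ near $q$.

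*The lower bound.* We now know that $|Du|\gtrsim d^{1/2}$ on $K\cap\{\frac12\le r\le2\}$. For $x\in K\cap S^2$, integrate $\partial_{e_0}u\gtrsim|Du|$ along the segment from $x-\frac12te_0$ to $x$. This gives $u\gtrsim d^{1/2}t\asymp U$. $\square$

## 5. The two ends of $L$

In this section, we determine the behavior of $L$ at the origin and at infinity.

### 5.1. The tangent cone at the origin

**Proposition 5.1.** *As $\rho\to0$, $\rho^{-1}L$ converges to $\mathcal C$, smoothly away from the origin.*

*Proof.* By Lemma 2.2, $u\le h\le U$ for large $r$. The comparison principle gives $u\le U$ on $K$.

Since $\sqrt u$ is concave and vanishes at the origin, $\rho^{-2}u(\rho x)$ increases as $\rho$ decreases. The limit $u_0$ is a solution, homogeneous of degree two, with $u\le u_0\le U$. By Proposition 4.4 and homogeneity, $u_0\ge cU$ for some $c>0$.

Fix $m<1$ and take $w$ from Lemma 2.4. Then $w\le cU\le u_0$ for large $r$, so $w\le u_0$ on $K$ by comparison. Letting $r\to0$ gives $mU\le u_0$. Hence $u_0=U$.

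By concavity, the gradients also converge locally uniformly in $K$. So every tangent cone at the origin contains the eight graphs whose closures form $\mathcal C$. By Lemma 4.3 it equals $\mathcal C$, with multiplicity one. Allard's theorem gives smooth convergence. $\square$

### 5.2. The geometry at infinity

Put $\beta=2\mu-3\in(\frac13,1)$, and define on $L\setminus\{0\}$
$$\ell=r^\beta,\qquad\varrho=\min(r,\ d+\ell).$$
Then (3.3) reads $|y|\lesssim(\ell d)^{1/2}$.

We say that an immersed submanifold has **bounded geometry at scale $\varrho$** if each point has a neighborhood in the submanifold which is a graph over the ball of radius $c\varrho$ in its tangent plane, and these graphs are bounded in every $C^k$ after dilation by $\varrho^{-1}$.

**Proposition 5.2.** *As $R\to\infty$, $\pm R^{-\mu}u(R\,\cdot)\to\pm h$ smoothly away from $Z$. Moreover, $L\setminus\{0\}$ has bounded geometry at scale $\varrho$, and*
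$$\int_{L\cap\{r\ge1\}}\varrho^{-5}<\infty.\tag{5.1}$$

*Proof.* Bounded geometry on bounded sets follows from Propositions 4.4 and 5.1. It remains to consider a sequence of points of $L$ tending to infinity. After passing to a subsequence, there are two cases.

Suppose first that $d/\ell\to\infty$. Over the ball of radius $d/2$, each sheet of $L$ is a smooth graph of height $O((\ell d)^{1/2})=o(d)$. By Lemma 4.1, its mass ratio tends to one. Allard's theorem and Schauder estimates give
$$|D^{k+1}u|\lesssim(\ell d)^{1/2}d^{-k}.$$
This is the required bound. Together with (3.1), it also proves the first assertion.

Suppose next that $d\lesssim\ell$. Translate the nearest point of $Z$ to the origin and dilate by $\ell^{-1}$. The error in (3.1) is $o(\ell^2)$ on bounded subsets of the dilated space. By (2.2), the rescaled functions $\ell^{-2}u$ therefore converge on each wedge to $c\,|\operatorname{Re}\zeta^{3/2}|$, where $\zeta$ is a complex coordinate normal to the ray. Their gradients converge inside the wedges, by concavity.

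So any limit current contains the graph $P$ of $\pm c\,\mathrm d\operatorname{Re}\zeta^{3/2}$. This is the product of a line and a smooth complex parabola, and it has density $2$ at infinity. The limit is calibrated and has density at most $2$ at infinity, so by monotonicity it equals $P$. The convergence is then smooth, which gives the required bound.

Finally, let $\sigma\ge R^\beta$. The part of $L$ where $r\asymp R$ and $\varrho\le\sigma$ lies within distance $C\sigma$ of $Z$. By the density bound, its volume is $O(R\sigma^2)$. Summing over dyadic $\sigma$, the integral of $\varrho^{-5}$ over $\{r\asymp R\}$ is $O(R^{1-3\beta})$. This is summable over dyadic $R$, because $\beta>1/3$. $\square$

Propositions 4.2, 4.4, 5.1 and 5.2 prove Theorem 1.2.

## 6. Smoothing the singular point

In this section, we prove Theorem 1.3. By symmetry, it suffices to take $j=1$.

Let $N\subset\mathbb C^3$ be an immersed Lagrangian. Its affine normal planes are Lagrangian. By Weinstein's theorem [We], there is a unique local symplectomorphism from a neighborhood of the zero section of $T^*N$ to $\mathbb C^3$ which extends the immersion and maps fibres into normal planes. We use it to identify small closed 1-forms on $N$ with nearby Lagrangians, which we call their graphs.

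The construction is local and commutes with dilations. If $N$ has bounded geometry at scale $\varrho$ and Lagrangian angle $\vartheta$, then the graph of $\alpha$ has angle
$$\vartheta-\mathrm d^*\alpha+Q(\alpha).\tag{6.1}$$
Here $Q$ is a smooth function of $(\varrho^{-1}\alpha,\nabla\alpha)$ which vanishes to second order, with uniform bounds after rescaling.

The set
$$N_0=\{|z_1|^2-1=|z_2|^2=|z_3|^2,\ z_1z_2z_3\in(-\infty,0]\}$$
is a smooth special Lagrangian diffeomorphic to $S^1\times\mathbb R^2$ and asymptotic to $\mathcal C$ [HL1]. Outside a compact set, it is the graph of a closed 1-form on $\mathcal C$. Invariance under the torus, complex conjugation and the exchange of $z_2$ and $z_3$ shows that this form is $c_0\,\mathrm d\theta_1$ for a constant $c_0\ne0$.

### 6.1. A harmonic 1-form on $L$

Both $L\setminus\{0\}$ and $\mathcal C\setminus\{0\}$ are the double cover of $\mathbb R^3\setminus\{0\}$ branched along $Z$. Matching the eight graphs, we may regard $\theta_1$ as a continuous circle-valued function on $L\setminus\{0\}$.

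**Lemma 6.1.** *There is a closed and coclosed 1-form $\alpha$ on $L\setminus\{0\}$, with the same periods as $\mathrm d\theta_1$, such that $|\nabla^k\alpha|\lesssim\varrho^{-1-k}$ for each $k$. Under the convergence of Proposition 5.1, it converges smoothly to $\mathrm d\theta_1$.*

*Proof.* The sets $\{\theta_1=0\}$ and $\{\theta_1=\pi\}$ lie over two opposite walls, so their distance apart is comparable to $r$. They are smooth surfaces, fixed respectively by the isometric involutions
$$\iota_0(z)=(\bar z_1,-\bar z_3,-\bar z_2),\qquad\iota_\pi(z)=(\bar z_1,\bar z_3,\bar z_2).$$
They cut $L\setminus\{0\}$ into two halves, which each involution exchanges.

Solve the Dirichlet problem with boundary values $\theta_1$ on $\{0\le\theta_1\le\pi\}\cap\{k^{-1}\le r\le k\}$, and let $k\to\infty$ along a subsequence. We obtain a harmonic function $\Theta$ with values in $[0,\pi]$, equal to $0$ and $\pi$ on the two surfaces and invariant under $\iota_0\iota_\pi$. Odd reflection extends it to a harmonic map $\Theta:L\setminus\{0\}\to\mathbb R/2\pi\mathbb Z$. Put $\alpha=\mathrm d\Theta$.

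Local lifts of $\Theta$ have bounded oscillation on intrinsic balls of radius $c\varrho$. So the estimates follow from Proposition 5.2.

The function $\theta_1$ is harmonic on $\mathcal C$. Any blow-up limit of $\Theta$ differs from it by a bounded harmonic function on the cone $\{0<\theta_1<\pi\}$ with zero boundary values. Such a function vanishes, by separation of variables. $\square$

### 6.2. Gluing

*Proof of Theorem 1.3.* We first fix a large $R$ and then take $\varepsilon$ small. All constants are independent of both.

Transfer $\alpha$ to $\varepsilon^{-1}L$ by dilation, and now write $\varrho$ for $1+\varepsilon^{-1}\varrho(\varepsilon\,\cdot)$. Consider the graph of $c_0\alpha$ over $\varepsilon^{-1}L\cap\{r\ge R\}$. By (6.1) and Lemma 6.1, its angle is $O(\varrho^{-4})$, with the corresponding bounds on derivatives.

On the annulus $R\le r\le2R$, this graph converges smoothly to $N_0$ as $\varepsilon\to0$. The Liouville form $y\cdot\mathrm dx$ is exact on both $L$ and $\mathcal C$, so it has the same periods on this graph as on $N_0$. The graph is therefore given over $N_0$ by an exact 1-form, whose potential we may take to tend to zero.

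Cutting off this potential, we obtain a complete immersed Lagrangian $N\cong S^1\times\mathbb R^2$ which equals $N_0$ for $r\le R$. It has bounded geometry at scale $\varrho$. For small $\varepsilon$, its angle $\vartheta$ is supported in $\{r\ge R\}$ and satisfies $|\nabla^k\vartheta|\lesssim\varrho^{-4-k}$. By (5.1) and scaling,
$$\int_N\varrho^{-5}\lesssim1,\qquad\int_{N\cap\{r\ge R\}}\varrho^{-5}\lesssim R^{-2}+\varepsilon^2.\tag{6.2}$$

The mean curvature of $N$ has length $|\nabla\vartheta|$, so its $L^3$ norm is small. The Michael–Simon inequality [MSi] then gives $\|\varphi\|_{L^6}\le C\|\nabla\varphi\|_{L^2}$ for compactly supported $\varphi$. By [Va], the heat semigroup satisfies $\|e^{s\Delta}\|_{L^{5/4}\to L^\infty}\le Cs^{-6/5}$. Hence
$$\mathcal Gg=-\int_0^\infty e^{s\Delta}g\,\mathrm ds$$
solves $\Delta\mathcal Gg=g$, and $\|\mathcal Gg\|_{L^\infty}\lesssim\|g\|_{L^\infty}+\|g\|_{L^{5/4}}$.

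Let $|\cdot|_{k,q}$ denote the $C^{k,1/2}$ norm on the intrinsic ball of radius $c\varrho$ about $q$, in the metric rescaled by $\varrho(q)^{-2}$. Define
$$\|\varphi\|_X=\sup_q|\varphi|_{2,q},\qquad\|g\|_Y=\|g\|_{L^{5/4}}+\sup_q\varrho(q)^2|g|_{0,q}.$$
By Schauder estimates, $\mathcal G:Y\to X$ is uniformly bounded.

For $\varphi,\varphi'$ small in $X$, we have
$$|Q(\mathrm d\varphi)-Q(\mathrm d\varphi')|_{0,q}\lesssim\varrho(q)^{-4}\big(\|\varphi\|_X+\|\varphi'\|_X\big)\|\varphi-\varphi'\|_X .$$
By (6.2), the same bound holds in $Y$ without the factor $\varrho^{-4}$, and $\|\vartheta\|_Y$ is as small as we wish. So
$$\varphi\mapsto-\mathcal G\big(\vartheta+Q(\mathrm d\varphi)\big)$$
is a contraction on a small ball of $X$. By (6.1), the graph of $\mathrm d\varphi$ at the fixed point is special Lagrangian. It is smooth by elliptic regularity. Let $L_1^\varepsilon$ be its dilate by $\varepsilon$.

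Return to the original meaning of $\varrho$. Outside a ball of radius $O(\varepsilon R)$, $L_1^\varepsilon$ is a normal graph over $L$ of size $O(\varepsilon^2\varrho^{-1})$ and slope $O(\varepsilon^2\varrho^{-2})$. Since $\varrho\to\infty$ at infinity, the asymptotic statements follow, with higher derivatives controlled by elliptic estimates.

In particular, $L_1^\varepsilon$ is properly immersed and has density $2$ at infinity. As in Proposition 4.2, its density is less than $2$ at every point. It therefore has no self-intersections. $\square$

We close with some remarks.

1. The form $\alpha$ is determined by a pair of opposite walls. So the three families correspond to the three ways of dividing the four rays into pairs, as do the linear resolutions of [CH2]. The Lagrangian $L$ is exact, while $L^\varepsilon_j$ is not.
2. Proposition 3.5 proves uniqueness only among solutions on $K$. We do not prove that $L$ and its smoothings exhaust the special Lagrangians asymptotic to $\pm\mathrm dh$.
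3. Theorems 1.2 and 1.3 provide local models for extending the theorem of [He] to branch sets with tetrahedral vertices. We have not carried out that gluing on a compact manifold.
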